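\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\H}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\set}{set}
\DeclareMathOperator{\Size}{Size}

\begin{document}
\title[Size minimizers for the Plateau problem]{Existence and nonexistence of size minimizers for the Plateau problem}
\author{Claude}
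\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a smooth, or only Ahlfors regular, closed curve in $\R^3$, we prove that
every solution of the Reifenberg Plateau problem with integer coefficients
carries an integral current bounded by the curve. Hence every such curve bounds
a size minimizing integral current. Neither the regularity nor the dimension can
be dropped: there is no size minimizer for a generic rectifiable Jordan curve in
$\R^3$, for a certain chord-arc curve in $\R^4$, and for some integral
$(d-1)$-cycle in $\R^n$ whenever $2\le d<n$.
\end{abstract}
\maketitle

\section{Introduction}

There are two classical homological forms of the Plateau problem. Reifenberg
\cite{Reifenberg} minimizes the Hausdorff measure of a compact set in which the
boundary is trivial in \v{C}ech homology. Federer and Fleming \cite{FF} minimize
the mass of an integral current. The first form produces the singularities of
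soap films, and the second produces an actual chain with the prescribed
boundary. To get both, one minimizes the \emph{size} of an integral current,
that is, its area counted without multiplicity.

Reifenberg's problem is now solved in great generality. After work of Almgren
\cite{Almgren} and De Pauw \cite{DePauw}, Fang \cite{Fang} proved that
minimizers exist for every compact boundary, every coefficient group and all
dimensions; see \cite{HP,FK,DDG} for other proofs and extensions. As is pointed
out in \cite{Fang}, this does not produce a size minimizer, because one still
has to put a current on the minimizing set. The existence of size minimizers was
left open even for smooth curves in $\R^3$; see also
\cite[Sections 2.5 and 2.6]{David}.

In this paper we construct that current for all Ahlfors regular curves in
$\R^3$. We also show that it need not exist if the curve is merely rectifiable
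or the space is larger.

We first fix the notation. Integral currents have compact support and finite
mass $\M$, as in \cite{Federer}. If $T$ is an integral $d$-current, $\set(T)$ is
the set of points where $\|T\|$ has positive upper $d$-density, and
\[
\mu_T=\H^d\res\set(T),\qquad \Size(T)=\mu_T(\R^n).
\]
Size is subadditive and is at most the mass. We call $T$ a \emph{size minimizer}
if $\Size(T)\le\Size(T')$ for every integral current $T'$ with
$\partial T'=\partial T$.

An integral $(d-1)$-cycle $\Gamma$ supported in a compact set $B$ defines a class
in $\check H_{d-1}(B;\Z)$; let $L$ be the subgroup that it generates. A compact
set $E\supset B$ \emph{spans} $\Gamma$ if $L$ is mapped to zero in
$\check H_{d-1}(E;\Z)$. By the continuity of \v{C}ech homology, this means that
$\Gamma$ bounds an integral current in each open neighborhood of $E$. We set
\[
m=m(B,\Gamma)=\inf\{\H^d(E\sm B): E\text{ spans }\Gamma\}.
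\]
The main theorem of \cite{Fang}, for the area integrand and the group $\Z$, says
that this infimum is attained. A spanning set which attains it will be called a
\emph{Reifenberg minimizer}.

\begin{definition}
Let $B$ be a compact connected set and $\Gamma$ an integral $1$-cycle supported
in $B$. The pair $(B,\Gamma)$ is \emph{$C_0$-regular} if
\[
\H^1(B\cap B(x,\rho))+\|\Gamma\|(B(x,\rho))\le C_0\rho
\quad\text{for every ball }B(x,\rho).
\]
\end{definition}

For example, $\Gamma$ may be any finite integer combination of $C^1$ closed
curves, polygons, or chord-arc curves (bi-Lipschitz images of a circle). The
curves may be knotted or linked, and may meet. One takes for $B$ their union
together with a few segments joining them. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(B,\Gamma)$ be a $C_0$-regular pair in $\R^3$. Then $\Gamma$ bounds a size
minimizer. More precisely, for every Reifenberg minimizer $E$ there is a size
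minimizer $T$ such that
\[
\partial T=\Gamma,\quad \spt T\subset E,\quad \Size(T)=\H^2(E),\quad
\M(T)\le C(\diam B)^2,
\]
where $C$ depends only on $C_0$.
\end{theorem}

Since every integral cycle bounds a mass minimizer and is spanned by a
Reifenberg minimizer, one might hope that no hypothesis is needed. This is so in
the elementary cases $d=1$ and $d=n$. It is false in all the others.

\begin{theorem}\label{thm:rect}
\begin{enumerate}[\rm(1)]
\item If $2\le d<n$, there is an integral $(d-1)$-cycle in $\R^n$ which bounds
no size minimizer.
\item For a residual set of maps $f\in W^{1,1}(S^1;\R^3)$, $f$ is injective and
the rectifiable Jordan curve $f_\#[S^1]$ bounds no size minimizer.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:R4}
If $n\ge4$, there is a chord-arc Jordan curve in $\R^n$ which bounds no size
minimizer.
\end{theorem}

We do not decide whether every \emph{smooth} boundary in $\R^n$, $n\ge4$, bounds
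a size minimizer. We also do not treat general integrands, or the variant with
singular homology which is asked for in \cite{Fang}.

Let us describe the closest earlier results. Morgan \cite{Morgan} proved that
size minimizing hypersurfaces exist when the boundary is smooth and lies on the
boundary of a convex body. De Pauw and Hardt \cite{PH} studied energies between
size and mass, whose minimizers they sought in the larger class of scans. De
Pauw \cite{DePauw} showed that for smooth curves in $\R^3$ the infimum of the
size is $m$; see also \cite{FFL}. David proposed to reach existence through a
complete description of minimal sets near the boundary. This has been carried
out for sets that slide on one side of a smooth surface \cite{FangC1}. For a
boundary curve, the tangent cones in $\R^3$ were recently classified by De Lellis
and Glaudo \cite{DG}, but the local description in \cite{DavidCurve} leaves out
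the points where three sheets meet along the curve, and the existence theorem of
David and Labourie \cite{DL} for the sliding problem has a hypothesis that
excludes such points. Our proof needs no description of the boundary
singularities.

We work instead with a real function $v$ on $\R^3\sm E$, the solid angle of
$\Gamma$, whose jumps across $E$ are the multiplicities we are looking for. This
is the covering space point of view of Brakke \cite{Brakke}, extended to infinite
covers by Tissot \cite{Tissot}. Liftings of circle valued maps with least jump
set were studied by Bellettini, Marziani and Scala \cite{BMS}, who showed that
in their setting a minimizer need not have bounded variation. The same danger is
present here: a thin component of $\R^3\sm E$ could wind many times around $B$
and make $v$ very large.

Our main tool, Proposition \ref{prop:liouville}, says that there are no such thin
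components when the boundary is a straight line. The traveling salesman theorem
\cite{Jones,Okikiolu} controls the places where $B$ is not nearly straight, and
a cut along the level sets of $v$ then bounds the mass. Away from $B$ we use the
local finiteness of minimal partitions, due to Massari and Tamanini \cite{MT},
and the elimination argument behind it (see also \cite{Leonardi}). For the
counterexamples, we use closely spaced boundary curves to force a minimizer to
follow a prescribed complex on which the multiplicities are too large.

\section{Existence of size minimizers for regular curves}

In this section we prove Theorem \ref{thm:main}. We use standard facts on sets
of finite perimeter \cite{AFP} and on stationary varifolds \cite{Allard,Simon}:
the monotonicity formula, the convex hull property, and Allard's interior
regularity theorem.

A function is \emph{piecewise constant} if its level sets form a Caccioppoli
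partition, that is, a countable partition whose perimeters have a finite sum. By
Federer's criterion \cite[4.5.11]{Federer}, a countable partition is of this
type as soon as all the essential boundaries lie in one set of finite $\H^2$
measure.

\begin{definition}
Let $B\subset\R^3$ be closed, with $\H^2(B)=0$, and let $\omega$ be a smooth
closed $1$-form on $\R^3\sm B$. A \emph{primitive} of $\omega$ in an open set $U$
is a function $v:U\to\R$ such that:
\begin{enumerate}[\rm(1)]
\item on each ball $D\Subset U\sm B$ we have $v=\varphi+u$, where $\varphi$ is
smooth, $d\varphi=\omega$, and $u$ is piecewise constant;
\item the measure $\mu_v=\H^2\res J_v$ is locally finite in $U$, where $J_v$ is
the jump set of $v$.
\end{enumerate}
We denote by $v^-<v^+$ the two traces of $v$ on $J_v$. We say that $v$ is
\emph{minimal} if $\mu_v(K)\le\mu_w(K)$ whenever $w$ is a primitive equal to $v$
outside the compact set $K\subset U$.
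\end{definition}

Let $v$ be minimal. Composing the functions $u$ with diffeomorphisms, we see that
$J_v$, with multiplicity one, is a stationary varifold in $U\sm B$. So $\mu_v$
has density at least $1$ on $\spt\mu_v\sm B$, and the closed set
\[
E_v=B\cup\spt\mu_v
\]
differs from $J_v$ by an $\H^2$-null set. On $U\sm E_v$ we take the smooth
representative of $v$, and $dv=\omega$ there. The components of $U\sm E_v$ are
the \emph{chambers} of $v$.

Now let $(B,\Gamma)$ be $C_0$-regular and set $\delta(x)=\dist(x,B)$. Let
$\omega$ be the $1$-form dual to the Biot--Savart field
\[
\frac1{4\pi}\int\frac{\vec\Gamma(y)\times(x-y)}{|x-y|^3}\,d\|\Gamma\|(y).
\]
The curl of this field is $\Gamma$, and the period of $\omega$ along a loop in
$\R^3\sm B$ is the linking number of the loop with $\Gamma$. Summing over dyadic
annuli gives $|\omega|\le C/\delta$. Suppose that $\diam B=1$. Then also
$|\omega|\le C/\delta^2$. Since $B$ is connected, it is covered by $C/\rho$ balls
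of radius $\rho$ when $\rho\le2$. Hence $|\{\delta\le\rho\}|\le C\rho^2$ and
\begin{equation}\label{eq:omega}
\int_{\{\delta\le\rho\}}|\omega|\le C\rho\qquad(0<\rho\le2).
\end{equation}
The periods being integers, there is a smooth map $\phi:\R^3\sm B\to\R/\Z$ which
tends to $0$ at infinity and satisfies $d\phi=\omega$.

The next lemma relates currents, primitives and spanning sets. For smooth curves
its first assertion is contained in \cite{DePauw}.

\begin{lemma}\label{le:dict}
With this notation, the following hold.
\begin{enumerate}[\rm(1)]
\item If $T$ is an integral current and $\partial T=\Gamma$, then $m\le\Size(T)$.
\item If $w$ is a primitive of $\omega$ in $\R^3$ and $J_w$ is bounded, then
$m\le\H^2(J_w)$.
\item If in addition $w=\phi$ modulo $\Z$ and $\int(w^+-w^-)\,d\mu_w<\infty$,
then $J_w$, suitably oriented and with multiplicity $w^+-w^-$, is an integral
current with boundary $\Gamma$.
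\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the approximation theorem \cite[4.2.20]{Federer}, for each $\eps>0$ there
is an image $T'$ of an integral polyhedral chain under a $C^1$ diffeomorphism
such that $\M(T-T')\le\eps$. Then $\H^2(\spt T')=\Size(T')\le\Size(T)+\eps$. Let
$R$ be a mass minimizing integral current with boundary $\Gamma-\partial T'$. The
set $\spt\partial R$ is $\H^2$-null, and $R$ has density at least $1$ on the rest
of its support. So $\H^2(\spt R)\le\M(R)\le\eps$. The set
$B\cup\spt T'\cup\spt R$ spans $\Gamma$, and therefore $m\le\Size(T)+2\eps$.

(2) By \eqref{eq:omega} and the coarea formula, $\phi$ has a regular value
$c\in(\frac14,\frac34)$ whose level set is bounded and has finite area. Let $v_0$
be the representative of $\phi$ in $(c-1,c]$. It is a primitive with jumps equal
to $1$, and it belongs to $SBV_{loc}(\R^3)$ by \cite[Proposition 4.4]{AFP}. The
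function $u=w-v_0$ is piecewise constant on every ball of $\R^3$, with jump set
in $J_w\cup J_{v_0}$. Let $u_j$ be its integer part $\lfloor u\rfloor$, truncated
at the levels $\pm j$. Then $v_0+u_j\in SBV_{loc}(\R^3)$ has approximate
differential $\omega$ and integer jumps. Its distributional gradient has zero
curl. So the jump part of this gradient, suitably oriented, is an integral
current $T_j$ with $\partial T_j=\Gamma$.

All the $T_j$ are carried by $J_w\cup J_{v_0}$, which has finite measure. At
almost every point of this set, the multiplicity of $T_j$ is eventually the jump
of $v_0+\lfloor u\rfloor$. This jump vanishes outside $J_w$, because $v_0$ has
integer jumps. Hence $\limsup\Size(T_j)\le\H^2(J_w)$, and (2) follows from (1).

(3) Now $u=\lfloor u\rfloor$, and the multiplicities of the $T_j$ are at most the
jump of $w$ plus $2$. By dominated convergence, $T_j$ converges in mass to the
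current in the statement.
\end{proof}

We turn to the case of a straight boundary. Let $(r,\theta,z)$ be cylindrical
coordinates, with $0\le\theta<2\pi$, and let $\Lambda=\{r=0\}$. For $q\in\R$ we
set $\omega_q=q\,d\theta/2\pi$ on $\R^3\sm\Lambda$. The \emph{phases} of a
primitive $v$ of $\omega_q$ are the level sets of $v-q\theta/2\pi$ modulo $q\Z$.
Each chamber lies in a phase. If we add a constant to $v$ on each phase, we get a
primitive whose jump set is contained in $J_v$. When $q=0$ the axis plays no
role: primitives are the functions that are locally piecewise constant, and
phases are level sets.

\begin{lemma}\label{le:comp}
Let $R_k\to R\in(0,\infty]$ and $\eps_k\to0$. Let $v_k$ be a primitive of
$\omega_q$ in $B(0,R_k)$ such that $\mu_{v_k}(K)\le\mu_w(K)+\eps_k$ whenever $w$
is a primitive equal to $v_k$ outside the compact set $K$. Then there are a
subsequence and a minimal primitive $v$ of $\omega_q$ in $B(0,R)$ such that
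\begin{enumerate}[\rm(1)]
\item $\mu_{v_k}\to\mu_v$ weakly;
\item for each phase $F$ of $v$ there are constants $a_k$ such that the sets
$F\cap\{v_k\ne v+a_k\}$ tend to the empty set locally in measure.
\end{enumerate}
\end{lemma}

We shall call such a $v$ a \emph{limit} of the $v_k$.

\begin{proof}
Comparison with $q\theta/2\pi$ in a ball gives
\begin{equation}\label{eq:upper}
\mu_{v_k}(B(0,\rho))\le C\rho^2+\eps_k .
\end{equation}
So we may assume that $\mu_{v_k}$ converges to a measure $\mu$. By the
compactness theorem for Caccioppoli partitions
\cite[Theorem 4.19 and Remark 4.20]{AFP}, we may also assume that the level sets
$\{v_k-q\theta/2\pi=c_i^k\}$, suitably numbered, converge locally in measure to
the sets $P_i$ of a partition of $B(0,R)$. After a diagonal extraction, each of
the relations $c_i^k-c_j^k=pq$, with $p\in\Z$, is either true for all large $k$
or false for all large $k$. Call $i$ and $j$ equivalent if one of these relations
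is eventually true. Choose numbers $c_i$ such that $c_i-c_j$ is the eventual
value of $c_i^k-c_j^k$ when $i$ and $j$ are equivalent, and is not in $q\Z$
otherwise. We set $v=q\theta/2\pi+c_i$ on $P_i$.

Let $D$ be a ball disjoint from $\Lambda$ and $\varphi$ a smooth branch of
$q\theta/2\pi$ on $D$. By the choice of the $c_i$, distinct level sets of
$v-\varphi$ in $D$ are limits of distinct level sets of $v_k-\varphi$. The lower
semicontinuity of perimeter gives $\mu_v\le\mu$, and $v$ is a primitive.

Fix one index $i$ in each equivalence class. For any primitive $w$, let
$\Phi_k(w)$ be obtained by adding $c_i^k-c_i$ to $w$ on the phase
$\{w-q\theta/2\pi\in c_i+q\Z\}$, for each of these indices. Then
$J_{\Phi_k(w)}\subset J_w$, and $\{\Phi_k(v)\ne v_k\}$ tends to the empty set
locally in measure. This gives (2).

Suppose that $w=v$ outside a compact subset of $B(0,\rho_0)$, with $\rho_0<R$.
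Along a subsequence, for almost every $\rho\in(\rho_0,R)$, the area of
$\partial B(0,\rho)\cap\{\Phi_k(v)\ne v_k\}$ tends to $0$. We compare $v_k$ with
the primitive equal to $\Phi_k(w)$ in $B(0,\rho)$ and to $v_k$ outside, and get
$\mu(B(0,\rho))\le\mu_w(B(0,\rho))$. For $w=v$ this shows that $\mu=\mu_v$. For
general $w$ it then shows that $v$ is minimal.
\end{proof}

Let $v$ be a minimal primitive of $\omega_q$, and let $x\in\Lambda$; if $q=0$, let
$x$ be any point. Radial diffeomorphisms centered at $x$ preserve $\omega_q$, so
the monotonicity formula holds at $x$. That is,
\[
\Theta(x,\rho)=\frac{\mu_v(B(x,\rho))}{\pi\rho^2}
\]
is nondecreasing in $\rho$, and if it is constant then $y-x$ is tangent to $J_v$
at almost every $y\in J_v$. In that case the level sets of $v-q\theta/2\pi$ are
cones with vertex $x$. If $v$ is defined in $\R^3$ and this happens at two
points, the level sets are also invariant under translations along the line
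through these points. Since $\mu_v$ is locally finite, $J_v$ is then a
\emph{book}: a finite union of half-planes bounded by that line.

The following is a uniform version of the local finiteness theorem of \cite{MT}.
We include a proof.

\begin{lemma}\label{le:int}
There is a constant $c>0$ with the following property. If $u$ is a minimal
primitive of $0$ in $B(x,\rho)$ and $x\notin\spt\mu_u$, then
\[
|B(x,\rho)\cap\{u=u(x)\}|\ge c\rho^3 .
\]
Consequently, a minimal primitive of $0$ in a ball takes at most $C$ values in
the concentric ball of half the radius, outside $\spt\mu_u$.
\end{lemma}

\begin{proof}
Let $u$ be minimal in $B(0,1)$ and let $c_1,\dots,c_N$ be real numbers. Set
$A=\{u\notin\{c_1,\dots,c_N\}\}$ and $V(s)=|A\cap B(0,s)|$. If we replace $u$ by
$c_i$ on $A\cap B(0,s)$, we remove the interface between $A$ and $\{u=c_i\}$ in
$B(0,s)$, and for almost every $s$ we add at most the area $V'(s)$. Summing over
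$i$, the perimeter of $A$ in $B(0,s)$ is at most $NV'(s)$. By the isoperimetric
inequality, $V^{2/3}\le C(N+1)V'$. Hence $V(1/2)=0$ if $V(1)$ is small enough in
terms of $N$. Together with Lemma \ref{le:comp}(2), this gives:

\smallskip
$(*)$ \emph{Let $u$ be a limit of minimal primitives $u_k$ of $0$, and suppose
that $u$ takes finitely many values in $B(y,s)$. Then for large $k$, $u_k$ takes
finitely many values in $B(y,s/2)$, and it takes each of them on a subset of
$B(y,s)$ whose volume is bounded below independently of $k$.}
\smallskip

We deduce that any minimal $u$ takes finitely many values near each point.
Indeed, let $u'$ be a limit of blow-ups of $u$ at that point; its level sets are
cones with vertex $0$. A limit of blow-ups of $u'$ at a point $y\ne0$ has a book
as its jump set, so it takes finitely many values. By $(*)$, $u'$ takes finitely
many values near $y$. By homogeneity and the compactness of the sphere, $u'$
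takes finitely many values in all. We conclude by applying $(*)$ again.

If the first assertion of the lemma were false, we could take a limit of
counterexamples in $B(0,1)$, with $c\to0$, and contradict $(*)$ at $y=0$. The
second assertion follows by adding volumes.
\end{proof}

We can now prove the key statement.

\begin{proposition}\label{prop:liouville}
Let $v$ be a minimal primitive of $\omega_q$ in $\R^3$. Then $r$ is unbounded on
every chamber of $v$.
\end{proposition}

\begin{proof}
Suppose not. After a dilation, some chamber $W$ lies in $\{r\le1\}$. Any union of
chambers has locally finite perimeter, with reduced boundary in $J_v$ up to a
null set. We write $W_z$ for the horizontal sections of $W$.

\emph{Step 1: an extremal counterexample.}
The inner trace minus the outer trace of $v$ on $\partial^*W$ takes countably
many values. So it equals some $h\ne0$ on a bounded set of area $2\kappa>0$. If
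we subtract $h$ from $v$ on $W\cap\{z_1<z<z_2\}$, we remove this set from $J_v$
and add at most two sections of $W$. Thus $|W_{z_1}|+|W_{z_2}|\ge2\kappa$ for
almost all large $-z_1$ and $z_2$. It follows that $|W_z|\ge\kappa$ for almost
every $z$ in some half-line.

Let $\mathcal K$ be the class of minimal primitives of $\omega_q$ in $\R^3$ for
which some union of chambers $W\subset\{r\le1\}$ satisfies $|W_z|\ge\kappa$ for
almost every $z\in\R$. When we take a limit as in Lemma \ref{le:comp}, the sets
$W$ subconverge locally in measure and the inequality $|D1_W|\le\mu_v$ persists,
so the limit set is again a union of chambers, up to a null set. Hence
$\mathcal K$ is closed under limits and under vertical translations. It is not
empty, since it contains a limit of translates of $v$ along the half-line above.

By \eqref{eq:upper}, the quantity $\Theta_\infty=\sup_\rho\Theta(0,\rho)$ is
finite. It is lower semicontinuous under limits, so it has a minimum on
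$\mathcal K$. From now on $v\in\mathcal K$ realizes this minimum, and $W$ is the
corresponding set. We claim that
\begin{equation}\label{eq:unif}
\Theta(x,\rho)\to\Theta_\infty\quad\text{as }\rho\to\infty,
\text{ uniformly in }x\in\Lambda .
\end{equation}
For each $x$ the left side increases to $\Theta_\infty$. If we had
$\Theta(x_k,\rho_k)\le\Theta_\infty-\eps$ with $\rho_k\to\infty$, a limit of the
$v(x_k+\cdot)$ would be an element of $\mathcal K$ with a smaller value of
$\Theta_\infty$. This proves \eqref{eq:unif}.

\emph{Step 2: the sheets far from the axis.}
Let $x_k\in\Lambda$ and $\rho_k\to\infty$. By \eqref{eq:unif}, any limit of
$v(x_k+\rho_k\,\cdot)$ has $\Theta\equiv\Theta_\infty$ at all points of $\Lambda$.
So its jump set is a book with $p=2\Theta_\infty$ distinct pages. By Lemma
\ref{le:comp}(1) and Allard's theorem, the rescaled sets $E_v$ converge to this
book smoothly, with multiplicity one, away from $\Lambda$. As the sequences were
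arbitrary, there is $r_0>1$ such that $E_v\cap\{r\ge r_0\}$ is a smooth minimal
surface, with uniform estimates at the scale $r$, which $(r,z)$ maps onto the
half-plane $\{r\ge r_0\}$ as a $p$-sheeted covering. Thus it consists of $p$
disjoint graphs $\theta=\theta_i(r,z)$ modulo $2\pi$, and we may assume that
$r|\nabla\theta_i|\le1/10$.

We claim that there are constants $\bar\theta_i$ such that, for large $r$ and all
$z$,
\begin{equation}\label{eq:decay}
|\theta_i-\bar\theta_i|\le C/r,\qquad|\nabla\theta_i|\le C/r^2 .
\end{equation}
The metric $dr^2+dz^2+r^2d\theta_i^2$ of a sheet is within a factor $1.01$ of the
flat one. So the sheet has a conformal parameter $\zeta$ in the closed upper
half-plane, such that $\zeta\mapsto(r,z)$ extends by reflection to a
$\frac32$-quasiconformal homeomorphism of the plane. The distortion estimate for
such maps \cite{Ahlfors} gives $r\le C(1+|\zeta|)^{3/2}$.

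The horizontal coordinates $x'=(x_1,x_2)$ are harmonic functions of $\zeta$, and
$|x'|=r_0$ on the real axis. Subtract from $x'$ the Poisson integral of its
boundary values, and reflect. We get an entire harmonic function, odd in
$\operatorname{Im}\zeta$, which grows less than quadratically. Therefore
$|x'-a\operatorname{Im}\zeta|\le r_0$ for some $a\in\R^2$, and $a\ne0$ because $r$
is unbounded. So the sheet stays within distance $r_0$ of a half-plane bounded by
$\Lambda$. This is the first estimate in \eqref{eq:decay}. The second follows from
the interior gradient estimate, at the scale $r$, for the bounded harmonic
function $r\sin(\theta_i-\bar\theta_i)$ on the sheet.

\emph{Step 3: each section can be shortened.}
Choose $s$ with $\pi s^2=\kappa/2$. For almost every $z$, the set
$W_z\cap\{r>s\}$ has area at least $\kappa/2$ and lies in the unit disk. Looking
along rays from the origin, we see that $\partial^*W_z\cap\{s\le r\le1\}$ has
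length at least $s\kappa$. By Lemma \ref{le:int}, applied in boundedly many balls,
the jumps of $v$ on this annulus take a number of values which is bounded
independently of $z$. So there is $\kappa'>0$ with the following property. For
almost every $z$ there is a number $h_z$ such that the jump set of the planar
function $v(\cdot,z)-h_z1_{W_z}$ is obtained from that of $v(\cdot,z)$ by removing
a part of $\{r\le1\}$ of length at least $\kappa'$.

\emph{Step 4: a better competitor.}
Let $\rho$ and $Z$ be large. By the coarea inequality, we can choose
$z_0\in(0,Z)$ as in Step 3 such that the length of the jump set of $v(\cdot,z_0)$
in $\{r<\rho\}$ is at most $Z^{-1}\mu_v(\{r<\rho,\ 0<z<Z\})$. We modify $v$ in the
cylinder $\{r<2\rho,\ 0<z<Z\}$.

For $r<\rho$ we use $v(\cdot,z_0)-h_{z_0}1_{W_{z_0}}$ at every height. This saves
an area of at least $\kappa'Z$. For $\rho\le r\le2\rho$ we move the sheets to
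\[
\theta_i'(r,z)=\chi(r)\,\theta_i(r,z_0)+(1-\chi(r))\,\theta_i(r,z),
\qquad\chi(r)=2-r/\rho .
\]
They remain disjoint and in the same order. Between two consecutive sheets, $v$ is
a branch of $q\theta/2\pi$ plus a constant, and we use the same expression between
the new sheets. No jump is created on $\{r=\rho\}$ or $\{r=2\rho\}$. By
\eqref{eq:decay}, $|\nabla\theta_i'|\le C/\rho^2$. So each new sheet has area at
most $\rho Z(1+C/\rho^2)$, while the old one had area at least $\rho Z$. The top
and the bottom of the cylinder cost at most $8\pi\rho^2$. Since $v$ is minimal,
\[
\kappa'Z\le CZ/\rho+8\pi\rho^2 .
\]
This is false if we choose first $\rho$ and then $Z$ large enough.
\end{proof}

By compactness, we get information near the flat parts of a regular curve.

\begin{lemma}\label{le:john}
There is $\lambda=\lambda(C_0)\ge2$ with the following property. Let $v$ be a
minimal primitive in $\R^3$ of the form $\omega$ associated to a $C_0$-regular
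pair $(B,\Gamma)$. Let $x\notin E_v$, and suppose that
\begin{equation}\label{eq:flat}
B\cap B(x,\lambda\delta(x))\text{ lies within distance }\delta(x)/\lambda
\text{ of a line.}
\end{equation}
Then there is $y\notin E_v$ with $\delta(y)\ge2\delta(x)$ and
$|v(y)-v(x)|\le\lambda$.
\end{lemma}

\begin{proof}
Suppose that for each integer $\lambda=k$ we have a counterexample
$(B_k,\omega^k,v_k,x_k)$. The statement is invariant under similarities. So we may
assume that $\dist(x_k,B_k)=1$, that the line is $\Lambda$, and that $|x_k|\le2$.
The forms $\omega^k$ are then eventually bounded on each compact subset of
$\R^3\sm\Lambda$. In particular their periods around $\Lambda$ are bounded
integers, and we may assume that they all equal $q$. On
$G_k=B(0,\sqrt k)\cap\{r>2/k\}$ we can write $\omega^k=\omega_q+d\psi_k$, where
the $\psi_k$ have uniformly bounded oscillation on each compact subset of
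$\R^3\sm\Lambda$.

Set $\tilde v_k=v_k-\psi_k$ on $G_k$, and $\tilde v_k=q\theta/2\pi$ on the rest of
$B(0,\sqrt k)$. This is a primitive of $\omega_q$. If $w$ is a competitor for
$\tilde v_k$, the function equal to $w+\psi_k$ on $G_k$ and to $v_k$ elsewhere is
a competitor for $v_k$. Hence $\tilde v_k$ satisfies the hypothesis of Lemma
\ref{le:comp} with $\eps_k=Ck^{-1/2}$; this error accounts for the cylinder
$\{r=2/k\}$ and for the part of $\{\theta=0\}$ inside it. Let $v$ be a limit of the
$\tilde v_k$.

By Lemma \ref{le:int} in $B(x_k,1/2)$, there is a set $A_k\subset B(0,3)$ of volume
at least $c$ on which $|v_k-v_k(x_k)|\le C$. The chambers of $v$ cover almost all
of $\R^3$. So, along a subsequence, there is a compact subset $K_1$ of a single
chamber $W$ such that $|A_k\cap K_1|$ is bounded below. By Proposition
\ref{prop:liouville}, $W$ contains a closed ball $K_2\subset\{r>3\}$. By Lemma
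\ref{le:comp}(2), we have $v_k=v+\psi_k+a_k$ on $K_1\cup K_2$, outside a set whose
volume tends to $0$. The oscillation of $v+\psi_k$ on $K_1\cup K_2$ is bounded. So
for large $k$ there is $y_k\in K_2\sm E_{v_k}$ such that $|v_k(y_k)-v_k(x_k)|$ is
bounded independently of $k$. Since $\dist(y_k,B_k)\ge2$, this is a contradiction.
\end{proof}

The last ingredient is the theorem of Jones \cite{Jones} and Okikiolu
\cite{Okikiolu}. For a cube $Q$, let $\beta(Q)\diam Q$ be the smallest radius of an
infinite round cylinder that contains $B\cap Q$. If $B\subset\R^3$ is compact and
connected, then
\begin{equation}\label{eq:jones}
\sum_{Q\text{ dyadic}}\beta(3Q)^2\diam Q\le C\,\H^1(B).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\diam B=1$. Constants will depend only on $C_0$. Lemma
\ref{le:dict}(1), applied to a cone over $\Gamma$, gives $m\le C$. By \cite{Fang}
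there is a Reifenberg minimizer; let $E$ be any one of them.

A loop in $\R^3\sm E$ does not link $\Gamma$, because $\Gamma$ bounds in its
complement. So $\phi$ lifts to a smooth function $v:\R^3\sm E\to\R$. This is a
primitive of $\omega$ with $J_v\subset E$. By Lemma \ref{le:dict}(2), $v$ is
minimal and $\H^2(J_v)=\H^2(E)=m$. For each integer $k\ge1$ we set
\[
a_k=\mu_v(\{v^+-v^-=k\}).
\]
It is enough to show that
\begin{equation}\label{eq:goal}
\sum_{k\ge1}k\,a_k\le C .
\end{equation}
Indeed, Lemma \ref{le:dict}(3) then gives a current $T$ with the four properties in
the statement, and $T$ is a size minimizer by Lemma \ref{le:dict}(1).

\emph{The set of values of $v$.}
For $0<\rho\le2$, let $\Sigma_\rho=v(\{\delta>\rho\}\sm E_v)\subset\R$, and let
$\sigma(\rho)$ be its Lebesgue measure. We claim that
\begin{equation}\label{eq:values}
\int_0^2\sigma(\rho)\,d\rho\le C .
\end{equation}
Decompose $\R^3\sm B$ into dyadic Whitney cubes $Q$, with
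$10\diam Q\le\delta\le C_1\diam Q$ on $Q$. Call $Q$ \emph{bad} if
\eqref{eq:flat} fails at some point $x\in Q$. In that case, the dyadic ancestor
$Q'$ of $Q$ with side length in $[\lambda\delta(x),2\lambda\delta(x))$ satisfies
$\beta(3Q')\ge c\lambda^{-2}$. Each $Q'$ comes from boundedly many $Q$. So
\eqref{eq:jones} gives
\begin{equation}\label{eq:bad}
\sum_{Q\text{ bad}}\diam Q\le C .
\end{equation}
By Lemma \ref{le:int} and the bound $|\omega|\le C/\delta$, each set $v(Q\sm E_v)$
is covered by $C$ intervals of length $1$. The same is true of $v(\{\delta\ge2\})$,
because $E_v$ lies in the convex hull of $B$ and $|\omega|\le C/\delta^2$.

Let $x\notin E_v$ satisfy $\delta(x)>\rho$. We apply Lemma \ref{le:john}
repeatedly, starting from $x$, until we reach a point $y$ which satisfies
$\delta(y)\ge2$ or lies in a bad cube $Q$. At each step $\delta$ at least doubles
and $v$ changes by at most $\lambda$. So $|v(x)-v(y)|$ is at most
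$\lambda\log_2(4/\rho)$ in the first case, and at most
$\lambda\log_2(C_1\diam Q/\rho)$ in the second. Hence
\[
\sigma(\rho)\le C\log\frac4\rho
+C\sum_{\substack{Q\text{ bad}\\ C_1\diam Q\ge\rho}}\log\frac{2C_1\diam Q}{\rho}.
\]
The term corresponding to $Q$ has integral at most $C\diam Q$, so \eqref{eq:values}
follows from \eqref{eq:bad}.

\emph{Cutting along level sets.}
We claim that
\begin{equation}\label{eq:cut}
k\,a_k\le C\rho\quad\text{whenever }0<\rho\le2\text{ and }\sigma(\rho)\le k/2 .
\end{equation}
For $t\notin\Sigma_\rho$, the level set $S_t=\{v=t\}\sm E_v$ lies in
$\{\delta\le\rho\}$. By the coarea formula and \eqref{eq:omega},
\[
\int_{\R\sm\Sigma_\rho}\H^2(S_t)\,dt\le C\rho .
\]
Take such a $t$ with $\H^2(S_t)<\infty$. The boundary of $\{v>t\}$ lies in the
bounded set $E_v\cup S_t$. So $w=v-k1_{\{v>t\}}$ is a primitive, and either $w$ or
$w+k$ equals $v$ outside a compact set. The jump set of $w$ lies in $E_v\cup S_t$,
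and it does not contain the points where $v^+-v^-=k$ and $v^-<t<v^+$. Since $v$ is
minimal,
\[
\mu_v(\{v^+-v^-=k,\ v^-<t<v^+\})\le\H^2(S_t).
\]
We integrate over $t\notin\Sigma_\rho$. Each point where the jump is $k$ is counted
for a set of $t$ of measure at least $k-\sigma(\rho)\ge k/2$. This proves
\eqref{eq:cut}.

\emph{Conclusion.}
Let $\rho_k$ be the measure of $\{\rho\in(0,2):\sigma(\rho)>k/2\}$. By
\eqref{eq:values}, $\sum_k\rho_k\le C$. Since $\sigma$ is nonincreasing,
\eqref{eq:cut} gives $ka_k\le C\rho_k$ whenever $\rho_k<2$. If $\rho_k=2$, then
$k\le C$ by \eqref{eq:values}, and these terms contribute at most $Cm\le C$. This
proves \eqref{eq:goal}, and the theorem.
\end{proof}

\section{Boundaries without size minimizers}

In this section we prove Theorems \ref{thm:rect} and \ref{thm:R4}. Let $T$ be a
$d$-dimensional size minimizer in $\R^n$. Pushing $T$ forward by diffeomorphisms,
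we see that $\set(T)$, with multiplicity one, is stationary outside
$\spt\partial T$. Therefore
\begin{equation}\label{eq:lower}
\mu_T(B(x,\rho))\ge\alpha_d\rho^d\quad\text{if }x\in\spt T\text{ and }
\rho\le\dist(x,\spt\partial T),
\end{equation}
where $\alpha_d$ is the volume of the unit $d$-ball. In particular
$\spt T\sm\spt\partial T\subset\set(T)$. Also, $\spt T$ lies in the convex hull of
$\spt\partial T$, so a cycle which bounds no size minimizer in a subspace bounds
none in $\R^n$. If $n=d+1$, then
\begin{equation}\label{eq:upper2}
\mu_T(B(x,\rho))\le C\rho^d\quad\text{if }\rho<\dist(x,\spt\partial T),
\end{equation}
because we can project $T\res B(x,\rho)$ onto the sphere from a point of the ball
which is not in $\spt T$.

We shall also use the following consequence of the decomposition of integral
$1$-currents into curves \cite[4.2.25]{Federer}. Suppose that all the points of
$\partial P$ in an open set $U$ have the same sign. Then each of them is joined to
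$\partial U$ by an arc which lies in $\spt P$, and in $\set(P)$ up to an
$\H^1$-null set.

\begin{lemma}\label{le:force}
Let $U\subset\R^n$ be open, let $K$ be a smooth oriented $d$-dimensional
submanifold, closed in $U$, and let $f$ be a smooth function on $K$ without
critical points. Let $T_N$ be integral currents such that, in $U$,
\[
\partial T_N=\sum_{j\in\Z}\partial[K\cap\{f<j/N\}].
\]
Then $\liminf_{N\to\infty}\mu_{T_N}(U)\ge\H^d(K)$.
\end{lemma}

\begin{proof}
Almost all of $K$ is covered by disjoint open subsets of $U$, in each of which a
$(1+\eps)$-bi-Lipschitz diffeomorphism sends $K$ into $\R^d\times\{0\}$ and $f$ to
a multiple of $x_1$. We then cover almost all of the image of $K$ by disjoint
cubes. So it is enough to prove the following. Let
$U=I\times I'\times(-\eta,\eta)^{n-d}$ and $K=I\times I'\times\{0\}$, where $I$ is
an interval and $I'$ is a $(d-1)$-cube, and let $f$ be a multiple of $x_1$. Then
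the lower limit is at least $(|I|-2\eta)|I'|$.

Slice $T_N$ by $(x_2,\dots,x_d)$. For almost every point of $I'$ we get an
integral $1$-current whose boundary in $U$ is a row of points of the same sign,
with spacing $s_N\to0$. Take those points which are at distance at least $\eta$
from the ends of $I$, and join each of them to $\partial U$ by an arc as above. Let
$X$ be the union of these arcs. Each component of $X$ has length at least $\eta$,
so there are at most $\H^1(X)/\eta$ components. We can make $X$ connected by adding
that many segments between consecutive points of the row. Hence
\[
(1+s_N/\eta)\,\H^1(X)\ge|I|-2\eta-2s_N .
\]
We integrate over $I'$, use the coarea inequality, and let $N\to\infty$.
\end{proof}

The next proposition says that the mass of a size minimizer is not controlled by
the mass and the diameter of its boundary. The construction resembles an
electrical transformer. A tube passes many times through a loop of high
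multiplicity, and then carries the multiplicity it has acquired over a long
distance.

\begin{proposition}\label{prop:tube}
Let $d\ge2$, $\eps>0$ and $k>0$. There is an integral $(d-1)$-cycle $\Gamma$ in the
ball $B(0,\eps)\subset\R^{d+1}$, with $\M(\Gamma)\le\eps$, such that every size
minimizer with boundary $\Gamma$ has mass greater than $k$. If $d=2$, we can take
for $\Gamma$ a Lipschitz loop of length at most $\eps$.
\end{proposition}

\begin{proof}
Write $x=(x',z)\in\R^d\times\R$ and $r=|x'|$. We shall choose a small $\eta>0$ and
then a large integer $N$, both depending only on $d$. Next we take a large integer
$M$, and finally an integer $\ell$ which is large in terms of $M$.

\emph{Step 1: the boundary.}
Let $D\subset\{z=-10\}$ be a $d$-dimensional disk of radius $CM^{1/d}$. Choose a
smooth arc $\gamma$ which starts at $(4e_1,0)$ and goes straight down to height
$-5$. It then stays in $\{z\le-5\}$ and crosses $D$ exactly $M$ times, always
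vertically and upwards. Finally it goes up the $z$-axis from height $-5$ to height
$\ell$. We keep its strands well separated, so that the solid tube $\mathcal T$ of
radius $1$ around $\gamma$ is embedded and meets $D$ in $M$ interior cross-sections.

Let $W=\{r=1,\ 0\le z\le\ell\}$. Let $K$ be the union of
$\overline{D\sm\mathcal T}$, of the lateral boundary of $\mathcal T$ in $\{z\le0\}$,
and of the end disk $\{r\le1,\ z=\ell\}$. We may assume that $K$ is at distance at
least $1$ from $\gamma\cap\{z\le\ell-1\}$. Let $c_t$ be the sphere $\{r=1,\ z=t\}$,
oriented like $\partial D$. Then $\partial D$ is homologous to $Mc_0$ in $K$, and
$c_\ell$ bounds in $K$. Set
\[
Y_s=\{\dist(\cdot,W)<s\},\qquad O=\{\dist(\cdot,K)<\eta\}\sm\overline{Y_{2\eta}} .
\]
Cover all of $K$ but an area $C\eta$ by finitely many disjoint smooth closed
$d$-balls in the smooth part of $K\cap O$. Let $\Gamma_K$ be a sum of finitely many
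concentric spheres in these balls. By Lemma \ref{le:force}, we can take the spheres
so close to each other that
\begin{equation}\label{eq:K}
\mu_T(O)\ge\H^d(K)-C\eta
\end{equation}
for every integral current $T$ whose boundary equals $\Gamma_K$ in
$O\sm\partial D$. Apart from a translation of the end disk, $\Gamma_K$ does not
depend on $\ell$. We set
\[
\Gamma=q\,\partial D+\Gamma_K+\sum_{j=0}^{N\ell}c_{j/N},\qquad
q=\lceil\ell^{d-1}M^{-(d-1)/d}\rceil .
\]
Let $T$ be a size minimizer with boundary $\Gamma$.

In the half-plane with coordinates $(r,z)$, $r>0$, consider the compact connected
sets $X$ that contain all the points $p_j=(1,j/N)$, $0\le j\le N\ell$. Let $\tau$
be the infimum of the areas $\H^{d-1}(S^{d-1})\int_Xr^{d-1}d\H^1$ of the sets
obtained by rotating them. In a rotated set of finite area, all the $c_{j/N}$ are
homologous as integral currents. So $\Gamma$ bounds in the union of this set and
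$K$, and
\begin{equation}\label{eq:comp}
\Size(T)\le\H^d(K)+\tau .
\end{equation}

\emph{Step 2: if $N\ge C/\eta$, then $\mu_T(Y_{2\eta})\ge\tau$.}
Let $x_1,\dots,x_b$ be a maximal $\eta/4$-separated subset of
$\spt T\cap\partial Y_\eta$. These points are at distance at least $\eta$ from
$\spt\Gamma$. By \eqref{eq:upper2}, there are radii $t_i\in(\eta/4,\eta/2)$ such
that $\H^{d-1}(\spt T\cap\partial B(x_i,t_i))\le C\eta^{d-1}$. The open set
$G=\bigcup_iB(x_i,t_i)\subset Y_{2\eta}$ contains $\spt T\cap\partial Y_\eta$, and
$\mu_T(G)\ge cb\eta^d$ by \eqref{eq:lower}.

Near $W$, slice $T$ by the half-planes $H_\xi=\{x'=r\xi\}$, $\xi\in S^{d-1}$. For
almost every $\xi$, the boundary of the slice in $Y_{2\eta}$ consists of the points
$p_j$, all with the same sign. So each $p_j$ is joined to $\partial Y_{2\eta}$ by an
arc in $\spt T\cap H_\xi$. Stop this arc when it first meets $\overline G$, which
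happens inside $Y_\eta$. The union $X_\xi$ of the stopped arcs has at most
$n_\xi=\#(\spt T\cap\partial G\cap H_\xi)$ components, and
$\int n_\xi\,d\xi\le Cb\eta^{d-1}$. Adding at most $n_\xi$ of the segments
$[p_j,p_{j+1}]$ makes $X_\xi$ connected. Hence
\[
\frac{\tau}{\H^{d-1}(S^{d-1})}\le\int_{X_\xi}r^{d-1}\,d\H^1+\frac{n_\xi}N .
\]
We integrate in $\xi$ and use the coarea formula. When $N\ge C/\eta$, this gives
\[
\tau\le\mu_T(Y_\eta\sm G)+Cb\eta^{d-1}/N
\le\mu_T(Y_\eta\sm G)+\mu_T(G)\le\mu_T(Y_{2\eta}).
\]

\emph{Step 3: the mass.}
By \eqref{eq:K}, \eqref{eq:comp} and Step 2, the complement of $O\cup Y_{2\eta}$ has
$\mu_T$-measure at most $C\eta$, with $C=C(d)$. Since $\spt\Gamma\subset K\cup W$,
\eqref{eq:lower} shows that $\spt T$ lies within distance $1/4$ of $K\cup W$ if
$\eta=\eta(d)$ is small enough. We now fix $\eta$ and $N$.

For $\xi\in S^{d-1}$ and $t\in(1,\ell-1)\sm N^{-1}\Z$, consider the following loop.
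It follows $\gamma$ up to $(0,t)$, goes radially to $(4\xi,t)$, goes to $(4e_1,t)$
in $\{r=4,\ z=t\}$, and comes straight down to $(4e_1,0)$. It links $\partial D$
exactly $M$ times. It links each $c_{j/N}$ with $j/N<t$ once, with the same sign,
and does not link the others. It does not link $\Gamma_K$, which bounds in $K$. So
its linking number with $\Gamma$ is at least $qM$ in absolute value.

The loop meets $\spt T$ only on the part of the radial segment where
$\frac34\le r\le\frac54$. Therefore, for almost every $(\xi,t)$, the slice of $T$ by
this segment has mass at least $qM$. Integrating, we get
\[
\M(T)\ge c\,qM(\ell-2)\ge c\,M^{1/d}\ell^d .
\]
On the other hand, for $\ell$ large in terms of $M$, we have
$\spt\Gamma\subset B(0,2\ell)$ and
\[
\M(\Gamma)\le CqM^{(d-1)/d}+C\ell+\M(\Gamma_K)\le C\ell^{d-1}.
\]
If $d=2$, the circles which form $\Gamma$ can be joined by segments of total length
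at most $C\ell$. Running through these segments in both directions, we write
$\Gamma$ as a single loop of length at most $C\ell$. The constants $c$ and $C$ do
not depend on $M$. So it remains to dilate by $\eps'/\ell$, where $\eps'$ is small
in terms of $\eps$ and $d$, and to take $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
We may assume that $n=d+1$. Let $\mathcal U_k$ be the set of integral
$(d-1)$-cycles which bound no size minimizer of mass at most $k$. We need two facts.

(a) \emph{Let $\Gamma_j=\Gamma+\partial R_j$ have bounded masses and supports, with
$\M(R_j)\to0$. If $\Gamma\in\mathcal U_k$, then $\Gamma_j\in\mathcal U_k$ for large
$j$.} Otherwise, along a subsequence, $\Gamma_j$ bounds a size minimizer $T_j$ of
mass at most $k$. By the compactness theorem \cite{FF}, we may assume that $T_j$
converges in the flat norm to an integral current $T$, with $\partial T=\Gamma$ and
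$\M(T)\le k$. Size is lower semicontinuous for the flat convergence of rectifiable
currents (see \cite{CDMS}). So for every $T'$ with boundary $\Gamma$,
\[
\Size(T)\le\liminf\Size(T_j)\le\liminf\Size(T'+R_j)\le\Size(T').
\]
This contradicts $\Gamma\in\mathcal U_k$.

(b) \emph{Let $\spt\Gamma\subset\overline{B(0,R)}$ and $|x|=R+4\rho$, with
$R,\rho>0$. Let $\Gamma'$ be the cycle of Proposition \ref{prop:tube}, translated to
$B(x,\eps)$. If $\eps$ is small enough, then $\Gamma+\Gamma'\in\mathcal U_k$.} Let
$T$ be a size minimizer with boundary $\Gamma+\Gamma'$. Let $R'$ be the cone over
$\Gamma'$ with vertex $x$, so that $\M(R')\le\eps^2$. Let $\pi$ be the nearest point
projection onto $\overline{B(0,R)}$. Comparing $T$ with $\pi_\#(T-R')+R'$, we get
\[
\Big(1-\Big(\frac R{R+\rho}\Big)^d\Big)\,\mu_T(\{|y|>R+\rho\})\le2\eps^2 .
\]
By \eqref{eq:lower}, $\spt T$ misses the sphere of radius $R+2\rho$ when $\eps$ is
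small. The part of $T$ outside this sphere is then a size minimizer with boundary
$\Gamma'$, and its mass is greater than $k$.

To prove (1), consider the closure, for the mass norm, of the set of integral
$(d-1)$-cycles supported in the open unit ball. It is a complete metric space of
integral cycles. In this space $\mathcal U_k$ is open, by (a) and the cone
construction, and dense, by (b). By Baire's theorem, some cycle lies in all the
$\mathcal U_k$. It bounds no size minimizer.

To prove (2), let $\mathcal V_k$ be the set of $f\in W^{1,1}(S^1;\R^3)$ such that
$f_\#[S^1]\in\mathcal U_k$. The straight homotopy between two loops $f$ and $g$ has
mass at most $\|f-g\|_\infty(\|f'\|_1+\|g'\|_1)$, so $\mathcal V_k$ is open by (a).
Any loop can be approximated in $W^{1,1}$ by a nonzero Lipschitz loop $f$ which is
constant on an interval where $|f|$ takes its maximum $R$. On this interval we insert
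a loop which goes straight to a point of $\Gamma'$, runs through $\Gamma'$, and comes
back the same way. With a suitable choice of $x$ in (b), the inserted loop has length
at most $C\rho$. So $\mathcal V_k$ is dense by (b). Finally, the injective maps form
a $G_\delta$ set, which is dense because it contains the smooth embeddings.
\end{proof}

In $\R^4$ there is room for a mapping telescope, along which multiplicities grow
geometrically. This gives a counterexample with a regular boundary.

\begin{proof}[Proof of Theorem \ref{thm:R4}]
We may assume that $n=4$, and we write $\R^4=\mathbb C^2$.

\emph{Step 1: the curve.}
Let $A(\zeta_1,\zeta_2)=\frac12(\zeta_2,\zeta_1)$. For $0\le s<1$, let $C_s$ be the
oriented embedded circle
\[
t\mapsto2^{-s}\big(\cos(\pi s/2)\,e^{it},\ \sin(\pi s/2)\,e^{4it}\big),
\qquad t\in\R/2\pi\Z,
\]
and set $C_{s+j}=A^j(C_s)$ for integers $j\ge1$. Thus $C_s$ lies on the sphere of
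radius $2^{-s}$. As $s$ increases to an integer $j$, $C_s$ converges to $C_j$ covered
four times. The set $K=\{0\}\cup\bigcup_{s\ge0}C_s$ has finite area $a$. Outside $0$
and the circles $C_j$, it is a smooth surface, transverse to the spheres centered at
$0$.

Let $N$ be a large integer, not divisible by $3$. Join each $C_{i/N}$, $i\ge0$, to
$C_{(i+1)/N}$ by a thin smooth rectangular band. We require that the band lie in the
shell between the two spheres, within distance $1/N$ of $K$, and that it meet these
spheres transversally and only along its two ends, which are short arcs of the two
circles. We give it a half twist if necessary, and orient it so that its boundary
cancels both arcs. We also require that the bands be disjoint, that $A$ map the $i$-th
band to the $(i+N)$-th, and that their sum $R_N$ have mass at most $1/N$. Set
\[
\Gamma_N=\sum_{i\ge0}C_{i/N}+\partial R_N .
\]
This is a Jordan curve with multiplicity one. It is made of an arc of $C_0$ and of two
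arcs that go from the unit sphere to $0$. It is piecewise smooth and without cusps
away from $0$, and $A^{-1}_\#\Gamma_N=\Gamma_N$ in the open unit ball.

It is a chord-arc curve. Indeed, let $x$ and $y$ be two of its points, with
$|y|\le|x|$, and let $c>0$ be small in terms of the curve. If $|x-y|\ge c|x|$, we join
them through the origin by a path of length at most $C|x|$. Otherwise a power of $A$
brings them to a fixed compact piecewise smooth part of the curve, where the estimate
is clear.

We record an upper bound. For $s\ge0$ and $\vartheta\in\Z$, the cycle
$\vartheta C_s+\sum_{i/N>s}C_{i/N}$ bounds an integral current of size at most
\begin{equation}\label{eq:fill}
\H^2(K\cap B(0,2^{-s}))+1/N .
\end{equation}
To see this, take a large integer $J$. Each $C_t$ with $s\le t\le J$ is homologous to
a multiple of $C_J$ in $K\cap\{|x|\le2^{-s}\}$. We fill $C_J$ and the remaining circles
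with cones, whose total size is at most $CN4^{-J}$.

\emph{Step 2: one scale.}
We claim that the following holds if $\eta$ is small and then $N$ is large. Let $T$ be
a size minimizer whose boundary equals $\Gamma_N$ in $B(0,1)$, and suppose that
\begin{equation}\label{eq:ind}
\mu_T(B(0,1))\le a+\eta^2/2 .
\end{equation}
Then
\begin{enumerate}[\rm(i)]
\item $\spt T\cap\{\frac14\le|x|\le\frac78\}$ lies within distance $\eta$ of $K$;
\item $\mu_T(B(0,\frac12))\le\frac14(a+\eta^2/2)$.
\end{enumerate}
It is enough to show that any sequence $T_N$ of such currents, with $N\to\infty$, has a
subsequence along which (i) and (ii) hold. We may assume that $\mu_{T_N}$ converges
weakly in $B(0,1)$. The measures associated to $P_N=T_N-R_N$ have the same limit. By
Lemma \ref{le:force}, applied to $P_N$, this limit is $\H^2\res K+e$, where $e$ is a
nonnegative measure. By \eqref{eq:ind}, its total mass is at most $\eta^2/2$. If (i)
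failed for infinitely many $N$, \eqref{eq:lower} would give a closed ball of radius
$\eta/2$, disjoint from $K$, of $e$-measure at least $\pi\eta^2/4$. This is impossible,
so (i) holds for large $N$.

For almost every $\rho=2^{-s}\in(0.6,0.8)$, the slice
\[
Z_\rho=\partial(P_N\res B(0,\rho))-(\partial P_N)\res B(0,\rho)
\]
is an integral cycle. On its support we have $\dist(x,C_s)\le C\dist(x,K)\le C\eta$.
The nearest point projection onto $C_s$ maps $Z_\rho$ to $\vartheta C_s$ for some
integer $\vartheta$. The straight homotopy between these two cycles has size at most
$C\int_{\set(Z_\rho)}\dist(x,K)\,d\H^1$. We replace $P_N\res B(0,\rho)$ by this homotopy
plus the filling in \eqref{eq:fill}, and add $R_N$ back. Since $T_N$ is a size minimizer,
\[
\mu_{T_N}(B(0,\rho))\le\H^2(K\cap B(0,\rho))
+C\int_{\set(Z_\rho)}\dist(x,K)\,d\H^1+\frac2N .
\]
We integrate in $\rho$, let $N\to\infty$, and use (i). This gives
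\[
e\big(\overline{B(0,1/2)}\big)\le C\int_{\{0.6\le|x|\le0.8\}}\dist(x,K)\,de\le C\eta^3 ,
\]
where $C$ is an absolute constant. If $C\eta<1/8$, (ii) follows for large $N$.

\emph{Step 3: the multiplicities.}
Suppose that $\Gamma_N$ bounds a size minimizer $T$. By \eqref{eq:fill} with $s=0$,
$\Size(T)\le a+2/N$. So $T$ satisfies \eqref{eq:ind} if $N$ is large. By (ii) and
induction, every $A^{-j}_\#T$, $j\ge0$, satisfies \eqref{eq:ind}, and hence (i).

Fix $\rho=2^{-s}\in(0.6,0.8)$ outside a null set. Let $Z^j$ be the slice of
$P^j=A^{-j}_\#(T-R_N)$ at the radius $\rho$. As above, $Z^j$ is homologous near $C_s$ to
$\vartheta_jC_s$, with $\vartheta_j\in\Z$. We have
\[
\partial\big(P^j\res\{\rho/2<|x|<\rho\}\big)
=Z^j-A_\#Z^{j+1}+\sum_{s<i/N<s+1}C_{i/N}.
\]
The coordinate $\zeta_2$ does not vanish on $K\cap\{0.3\le|x|\le0.8\}$. So, for small
$\eta$, the closed form $d\arg\zeta_2/2\pi$ is smooth near the support of the current
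whose boundary we just computed. Its period on $C_t$ is $4$ for $0<t<1$, and $1$ for
$1\le t<2$. Evaluating the identity on this form, we get
\[
\vartheta_{j+1}=4\vartheta_j+b,
\]
where $b$ does not depend on $j$ and is a sum of $N$ terms equal to $1$ or $4$. Thus
$b\equiv N\not\equiv0$ modulo $3$, and $3\vartheta_0+b$ is a nonzero integer. Since
$3\vartheta_j+b=4^j(3\vartheta_0+b)$, we obtain
\[
\M(Z^j)\ge c|\vartheta_j|\ge c\,(4^j-4N)/3 .
\]
We integrate in $\rho$ and scale back. The mass of $T-R_N$ in the shell
$\{0.6<2^j|x|<0.8\}$ is at least $c\,4^{-j}(4^j-4N)$. These shells are disjoint, so
$T-R_N$ has infinite mass. This contradiction completes the proof.
\end{proof}

\end{document}
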